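\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}

\title[A polynomial zero--one law]{A polynomial zero--one law for random walks in random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the directional zero--one law for random walks in i.i.d.\ random environments on $\Z^d$, $d\geq2$. The probabilities of crossing a box of length $n$ without backtracking, in one direction and in the opposite one, have a product of order at most $n^{-c}$. The exponent does not depend on the law of the environment, and transition probabilities are allowed to vanish. We deduce a rate in the law of large numbers for centrally symmetric environments, at any strength of disorder.
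\end{abstract}

\maketitle

\section{Introduction and results}

We show that the directional zero--one law for random walks in random environments holds in finite boxes, up to an error which is a negative power of the size of the box. We begin with the model. Let $d\geq2$ and let $\mu$ be a law on the probability vectors indexed by the unit vectors of $\Z^d$. The environment $\omega=(\omega_x)_{x\in\Z^d}$ is i.i.d.\ with marginal $\mu$, and $\EE$ is the corresponding expectation. Under the quenched law $P_{x,\omega}$, the walk $(X_t)$ starts at $x$ and jumps from $z$ to $z+e$ with probability $\omega_z(e)$. The annealed law $P_x$ is the joint law of $\omega$ and of this walk. Our only standing assumption is
\[
\kappa:=\min_{|e|=1}\EE[\omega_0(e)]>0 .
\]
It is weaker than strict ellipticity, which asks that $\omega_0(e)>0$ almost surely for every $e$.

Kalikow \cite{KAL} asked whether the probability of escaping to infinity in a given direction is always $0$ or $1$. For elliptic environments, the point is to show that the walk cannot escape in two opposite directions. This is now known \cite{ZM,OAI}, but only as a statement about infinite trajectories. It leaves open the possibility that the walk keeps either of two opposite directions over a distance $n$ with probabilities which decay arbitrarily slowly. We rule this out for crossings of boxes.

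Call $h(x)=x\cdot e_1$ the \emph{level} of $x$. Let $p^\pm(n,w)$ be the probability under $P_0$ that the walk reaches level $\pm n$ before it visits level $\mp1$ or a site $x$ with $\max_{i\geq2}|x\cdot e_i|>w$. Our main result is the following.

\begin{theorem}\label{th:main}
For every $d\geq2$ and $a\geq1$ there is $c=c(d,a)>0$ such that, for every law $\mu$ with $\kappa>0$ and every $n\geq1$,
\[
p^+(n,n^a)\,p^-(n,n^a)\leq\kappa^{-1}n^{-c}.
\]
\end{theorem}

Say that $\mu$ is \emph{centrally symmetric} if $(\omega_0(-e))_e$ has the same law as $(\omega_0(e))_e$. In that case $p^+=p^-$, so each factor decays polynomially. This has a consequence for the displacement.

\begin{theorem}\label{th:lln}
There is $b=b(d)>0$ with the following property. If $\mu$ is centrally symmetric and $\kappa>0$, then for some $C=C(d,\kappa)$ and all $n\geq2$,
\[
P_0\Big(\max_{t\leq n}|X_t|\geq\frac{Cn}{(\log n)^b}\Big)\leq C\exp(-n^b).
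\]
\end{theorem}

The zero--one law was proved for $d=2$ by Zerner and Merkl \cite{ZM}, see also \cite{Z07}. For $d\geq3$ and strictly elliptic environments it is the subject of the recent preprint \cite{OAI}. Earlier, Berger \cite{BER} had excluded two non-zero velocities for uniformly elliptic walks in $d\geq5$. The proof in \cite{OAI} assumes that both escape probabilities are positive, so that regeneration pieces have finite mean length, and it compares two estimates on a number of contacts. It states no bound at finite $n$, and we know of no earlier rate valid for general i.i.d.\ environments.

For centrally symmetric, strictly elliptic laws, the zero--one law together with \cite{SZ,Z02} gives $X_n=o(n)$. The sharper results known to us require small disorder \cite{BK,BZ} or a special structure, such as balanced environments \cite{LAW}. Without ellipticity, the velocity was recently shown to be deterministic for two-valued environments \cite{HS}. Theorem \ref{th:lln} applies for instance to their orthant model with parameter $1/2$.

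Our proofs are self-contained, but several ideas come from these works. Making two opposite walks meet, and then looking at quenched exit probabilities at the meeting point, is the method of \cite{ZM,Z07}. Three devices are taken from \cite{OAI}: starting one path at the random endpoint of the other, paying for this alignment with an increment of entropy, and summing the maxima of the posterior probabilities of the endpoint. The decomposition into irreducible bridges goes back to Kesten \cite{KES}, and to \cite{SZ} for this model. The last inequality in \eqref{eq:wald} is a finite version of an identity of Zerner \cite[Lemma 3.2.5]{ZEI}. The proof of Theorem \ref{th:lln} is a multiscale form of the argument of \cite{Z02}.

The new points are Proposition \ref{pr:fixed} and Proposition \ref{pr:near}. The first excludes contacts at a single scale by a resampling argument, with no assumption of finite mean. The second is a power bound which involves only ratios of scales. Together they allow us to work when both crossing probabilities tend to zero.

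Some questions remain. Our proof gives no useful value of $c$. It is restricted to coordinate directions, and it uses the polynomial width of the box to bound an entropy; we do not obtain the same bound for infinite slabs. Finally, the bound of Theorem \ref{th:lln} is far from the diffusive order that one expects.

We end the section with notation. For a finite nearest-neighbour path $\gamma=(\gamma_0,\dots,\gamma_t)$, put
\[
W_\omega(\gamma)=\prod_{j<t}\omega_{\gamma_j}(\gamma_{j+1}-\gamma_j),\qquad W(\gamma)=\EE[W_\omega(\gamma)].
\]
We write $\alpha\preceq\gamma$ if $\alpha$ is an initial segment of $\gamma$. We write $\alpha\dashv\beta$ if the last site of $\alpha$ lies on $\beta$ and no earlier site of $\alpha$ does. In that case the two paths depart from disjoint sets of sites, so
\begin{equation}\label{eq:product}
W(\alpha)W(\beta)=\EE[W_\omega(\alpha)W_\omega(\beta)].
\end{equation}
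The path $\gamma$ is a \emph{positive bridge} of \emph{height} $L\geq1$ if
\[
h(\gamma_0)\leq h(\gamma_j)<h(\gamma_t)=h(\gamma_0)+L\qquad\text{for all }j<t.
\]
Negative bridges are defined with $-h$ in place of $h$. A bridge is \emph{irreducible} if it is not the concatenation of two bridges of the same sign. Every bridge is in a unique way a concatenation of irreducible ones, and its weight $W$ is the product of their weights.

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that the theorem fails for some $d$ and $a$. Take counterexamples for $c=1,\frac12,\frac13,\dots$ Since $\kappa\leq\frac14$, this gives a sequence of pairs $(\mu,n)$ along which
\begin{equation}\label{eq:contra}
n\to\infty,\qquad\kappa\geq n^{-o(1)},\qquad p^+(n,n^a)\,p^-(n,n^a)\geq n^{-o(1)} .
\end{equation}
All limits are taken along this sequence, and all assertions concern terms far enough in it. ``With high probability'' means with probability tending to $1$. The constants $C$ depend only on $d$ and $a$.

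We will draw a negative path, start an independent positive path at its endpoint, and look at the highest level where the two meet. We will show that this level can be neither far from the endpoint nor close to it.

\medskip
The first step is a renewal structure. A \emph{block} is an irreducible bridge of diameter at most $2n^a$ for the sup norm. A bridge is \emph{admissible} if it is a concatenation of blocks. Let $u_\pm(k)$ be the probability under $P_0$ that the walk begins with an admissible bridge of sign $\pm$ and height $k$, with $u_\pm(0)=1$. An admissible bridge stopped when it first visits an intermediate level is again admissible. Hence $u_\pm$ is non-increasing. Moreover $p^\pm(n,n^a)\leq u_\pm(n)$.

The blocks of a given sign starting at $0$ have total weight at most $1$, since otherwise the renewal sequence $u_\pm$ would grow exponentially. Give the missing mass to the straight path of height $n+1$. This defines a probability law on \emph{pieces} of each sign. Under a probability $Q$, with expectation $E_Q$, take an i.i.d.\ sequence of negative pieces and an independent i.i.d.\ sequence of positive pieces.

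For either sign, let $H_j$ be the total height of the first $j$ pieces. The numbers $H_j$, $j\geq0$, are the \emph{renewal heights}. An integer $k\leq n$ is a renewal height with probability $u(k)$. For $r\geq1$ put
\[
m(r)=E_Q[H_1\wedge r],\qquad U(r)=E_Q\big[\#\{j\geq0:H_j<r\}\big].
\]
We add the subscript $\pm$ when the sign matters. Both $m(r)$ and $r/m(r)$ are non-decreasing, and $m(1)=1$. We have
\begin{equation}\label{eq:wald}
r\leq U(r)m(r)\leq2r,\qquad u(k)m(k)\leq1\quad(1\leq k\leq n).
\end{equation}
The first bounds are Wald's identity for the heights truncated at $r$. The last one follows from $1=\sum_{j\leq k}u(j)Q(H_1>k-j)$ and the monotonicity of $u$. By Markov's inequality, for $M\geq1$,
\begin{equation}\label{eq:markov}
Q(H_M\geq r)\leq\frac{Mm(r)}{r},\qquad Q(H_M<r)\leq\frac{2r}{Mm(r)} .
\end{equation}

Let $A^i$ be the concatenation of the first $i$ negative pieces, started at $0$. Let $S_i$ be its endpoint and $\eta(i)$ the Shannon entropy of $S_i$. The function $\eta$ is non-decreasing and $\eta(i)\leq d\log(4in^a+1)$. For $0\leq M\leq i$, the mutual information between $S_i$ and the first $i-M$ pieces is $\eta(i)-\eta(M)$.

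We now choose the scale at which we work.

\begin{lemma}\label{le:scale}
There are powers of two $s\in[n^{1/3},n^{3/4}]$ and numbers $\delta\to0$ with the following properties, where $N=\lfloor s/m_-(s)\rfloor$.
\begin{itemize}
\item[i)] $m_\pm(s)\leq(2t)^\delta m_\pm(s/t)$ for $1\leq t\leq s$, and $m_\pm(ts)/m_\pm(s)\to1$ for every fixed $t>0$.
\item[ii)] $\eta(3N)\leq C\log s$, and $\eta(3N)-\eta(M)\leq C\log(2N/M)$ for $1\leq M\leq N$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $J=\lfloor\log_2n\rfloor$, $F(r)=\log(m_+(r)m_-(r))$ and $\Phi(r)=\eta(\lfloor3r/m_-(r)\rfloor)$. For $1\leq j\leq J$ consider the non-negative numbers
\[
\Delta_j=F(2^j)-F(2^{j-1}),\qquad\Delta'_j=\Phi(2^j)-\Phi(2^{j-1}).
\]
By \eqref{eq:contra} and \eqref{eq:wald}, $\sum\Delta_j\leq\varepsilon J$ for some positive $\varepsilon\to0$. Also $\sum\Delta'_j\leq\Phi(n)\leq CJ$.

For a non-negative sequence of sum $\Sigma$, at most $2\Sigma/\lambda$ indices belong to an interval on which the average exceeds $\lambda$ (the Hardy--Littlewood inequality). So there is $j\in[J/2,3J/4]$ such that, on every interval containing $j$, the averages of $\Delta$ and $\Delta'$ are at most $\sqrt\varepsilon$ and $C$ respectively. Then i) holds with $s=2^j$ and $\delta=2\sqrt\varepsilon$. In particular $N=s^{1-o(1)}$.

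The first part of ii) follows from $\eta(3N)\leq\Phi(s)\leq Cj$. For the second, let $k=\lceil2\log_2(6N/M)\rceil$. If $k>j$, the first part suffices. Otherwise $r=2^{-k}s$ satisfies $3r/m_-(r)\leq6N2^{-k/2}\leq M$, so that $\eta(3N)-\eta(M)\leq\Phi(s)-\Phi(r)\leq Ck$.
\end{proof}

At scale $s$ the heights obey a law of large numbers. For either sign and every fixed $t>0$, in probability,
\begin{equation}\label{eq:lln}
\begin{gathered}
\text{the first $\lfloor ts/m(s)\rfloor$ pieces have total height $(t+o(1))s$}\\
\text{and maximal height $o(s)$.}
\end{gathered}
\end{equation}
Indeed, for fixed $\xi>0$,
\[
Q(H_1\geq\xi s)\leq\frac{2\,(m(\xi s)-m(\xi s/2))}{\xi s}=o\big(m(s)/s\big),
\]
while the sum of the heights truncated at $\xi s$ has mean $(t+o(1))s$ and variance at most $(t+o(1))\xi s^2$.

Let $A$ and $B$ be the concatenations of the negative and of the positive pieces, started at $0$ and stopped at the last renewal height not exceeding $10s$. They consist of blocks only. By \eqref{eq:lln}, with high probability they have height at least $9s$ and all their blocks have height $o(s)$. The next three lemmas relate these paths to the true walk. They also hold with the two signs exchanged.

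\begin{lemma}\label{le:density}
For every path $\alpha$ from $0$, $Q(\alpha\preceq A)\leq Cm_-(s)W(\alpha)$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ has at least one step. Let $r=10s$. On $\{\alpha\preceq A\}$, the piece in which $\alpha$ is completed ends at some height $H\leq r$, and the later pieces are independent of the pieces so far. They produce on average $U(r)$ renewal heights in $[H,H+r)$, counting $H$. At each such height $k$, the concatenation is an admissible bridge of height $k$ beginning with $\alpha$. For a given $k\leq2r$, these bridges have total weight at most $W(\alpha)$. Thus $Q(\alpha\preceq A)U(r)\leq2rW(\alpha)$, and \eqref{eq:wald} concludes.
\end{proof}

Say that a path \emph{rises by} $w$ if its level at some time exceeds its level at an earlier time by at least $w$. A negative bridge whose blocks have height less than $w$ does not rise by $w$.

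\begin{lemma}\label{le:back}
Let $w=\xi s$, where $\xi<1$ is a fixed power of two. Let $R$ be the event that $X$ begins with an admissible negative bridge of height $w$ and rises by $w$ before reaching level $-4s$. Then $m_-(s)P_0(R)\to0$.
\end{lemma}

\begin{proof}
Let $v(k)$ be the probability that $X$ begins with an admissible negative bridge of height $k$ whose blocks all have height less than $w$. For $k\geq4s$ this event is disjoint from $R$, and both are contained in the event defining $u_-(w)$. So
\[
P_0(R)+v(k)\leq u_-(w)\leq(1+o(1))/m_-(s).
\]
Fix $D>8$. By \eqref{eq:lln}, $\sum_{k\leq Ds}v(k)\geq(D-o(1))s/m_-(s)$. The terms with $k<4s$ contribute at most $U(4s)\leq8s/m_-(s)$. Hence $v(k)\geq(1-8/D-o(1))/m_-(s)$ for some $k\geq4s$. As $D$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{le:splice}
Let $y\in\Z^d$ and $\theta\in(0,1)$. Let $0\leq k\leq k'$ and $\ell>h(y)+k'$ be integers. Let $\mathcal B$ be the set of paths from $y$ which begin with an admissible positive bridge of height $k$, end at their first visit to level $\ell$, and do not go below level $h(y)+k$ after their first visit to level $h(y)+k'$. Put
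\[
G=\big\{z:\ h(y)+k\leq h(z)\leq\ell,\ \ P_{z,\omega}(\text{level $\ell$ is hit before level $h(y)+k-1$})>\theta\big\}.
\]
Let $g\geq0$ be a function on the paths from $0$ which vanishes on those going below level $h(y)+k'$. Put
\[
g^*=\sup_tg(X_0,\dots,X_t),\qquad g^G=\sup_tg(X_0,\dots,X_t)\mathbf 1_{\{X_t\in G\}} .
\]
Then
\begin{multline*}
\sum_{\beta\in\mathcal B}\ \sum_{\alpha\dashv\beta}g(\alpha)\,Q(\alpha\preceq A)\,Q(\beta\preceq y+B)\\
\leq Cm_-(s)m_+(s)u_+(k)\big(\theta E_0[g^*]+E_0[g^G]\big).
\end{multline*}
\end{lemma}

\begin{proof}
By Lemma \ref{le:density} and \eqref{eq:product}, the left side is at most $Cm_-(s)m_+(s)$ times the expectation of
\[
Y=\sum_{\beta\in\mathcal B}W_\omega(\beta)\sum_{\alpha\dashv\beta}g(\alpha)W_\omega(\alpha).
\]
Let $\varphi(\omega)$ be the quenched probability that the walk from $y$ begins with an admissible positive bridge of height $k$. Then $\sum_{\beta\in\mathcal B}W_\omega(\beta)\leq\varphi$.

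Call $\beta\in\mathcal B$ exceptional if it visits a site outside $G$ of level at least $h(y)+k'$. By the quenched Markov property at the first such visit, the exceptional paths have total quenched weight at most $\theta\varphi$.

For a given $\beta$, at most one initial segment $\alpha$ of a trajectory satisfies $\alpha\dashv\beta$. So the inner sum in $Y$ is at most $E_{0,\omega}[g^*]$, and at most $E_{0,\omega}[g^G]$ if $\beta$ is not exceptional. Therefore
\[
Y\leq\varphi\cdot\big(\theta E_{0,\omega}[g^*]+E_{0,\omega}[g^G]\big).
\]
The factor $\varphi$ has mean $u_+(k)$ and depends on the environment below level $h(y)+k$. The other factor depends on the environment at the remaining levels. They are thus independent.
\end{proof}

We can now show that opposite paths with prescribed starting points do not meet in the bulk.

\begin{proposition}\label{pr:fixed}
Let $w=\xi s$, where $\xi\leq\frac1{16}$ is a fixed power of two. Let $\pi(y)$ be the probability that $A$ and $y+B$ have a common site with level in $[h(y)+4w,-4w]$. Then $\pi(y)\to0$, uniformly over all $y$ with $-4s\leq h(y)\leq-2s$.
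\end{proposition}

\begin{proof}
All estimates below are uniform in $y$. Let $\chi$, $\chi^{\rm top}$ and $\chi^{\rm bot}$ be the indicators that the two paths have a common site with level, respectively, in
\[
[h(y)+4w,-4w],\qquad[-5w,-4w],\qquad[h(y)+4w,h(y)+5w].
\]
We first prove that
\begin{equation}\label{eq:allornone}
\chi=\chi^{\rm top}=\chi^{\rm bot}\qquad\text{with high probability.}
\end{equation}
Suppose that $\chi=1$ and $\chi^{\rm top}=0$, that both paths have height at least $9s$, and that their blocks have height less than $w$. There is a common site $z$ with $h(y)+4w\leq h(z)<-5w$. Let $\beta$ be $y+B$ stopped at level $-4w$. Since the blocks are short, $z$ lies on $\beta$, and $\beta\in\mathcal B$ for the choice $k=w$, $k'=3w$, $\ell=-4w$.

Let $\alpha$ be $A$ stopped at its first visit to $\beta$. This happens no later than its first visit to $z$, so $\alpha$ does not go below level $h(y)+3w$. As $\chi^{\rm top}=0$, it ends below level $-5w$. In particular it begins with an admissible negative bridge of height $w$. Let $g$ be the indicator of these three properties.

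We have $E_0[g^*]\leq u_-(w)$. From a site of $G$ below level $-5w$, the walk rises by $w$ before reaching level $-4s$ with quenched probability more than $\theta$. Hence $\theta E_0[g^G]\leq P_0(R)$. Lemmas \ref{le:back} and \ref{le:splice} give, for each fixed $\theta$,
\begin{align*}
Q(\chi=1,\chi^{\rm top}=0)&\leq o(1)+Cm_-(s)m_+(s)u_+(w)\big(\theta u_-(w)+\theta^{-1}P_0(R)\big)\\
&\leq C\theta+o(1).
\end{align*}
The same argument with the two paths exchanged applies to $\chi^{\rm bot}$. This proves \eqref{eq:allornone}.

Next we show that $\chi$ is nearly constant. Say that a variable \emph{ignores} a family of pieces if replacing them by independent copies changes it with probability $o(1)$. This property passes to the union of two families. It is not affected by changing the variable on an event of probability $o(1)$.

Split the negative pieces into three families: $\mathcal A_1$ consists of the first $\lfloor6w/m_-(s)\rfloor$, $\mathcal A_2$ of the next $\lfloor6w/m_-(s)\rfloor$, and $\mathcal A_3$ of the rest. With high probability, each of the first two families has total height between $5w$ and $7w$. On that event $\chi^{\rm top}$ is determined by $\mathcal A_1$ and $B$. So $\chi^{\rm top}$ ignores $\mathcal A_2$ and $\mathcal A_3$, and by \eqref{eq:allornone} so does $\chi^{\rm bot}$.

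On the same event, $\chi^{\rm bot}$ depends on $\mathcal A_1$ and $\mathcal A_2$ only through the sum of their displacements. It is therefore unchanged when these two families are swapped, and so it also ignores $\mathcal A_1$. Thus $\chi$ ignores all the negative pieces. In the same way it ignores all the positive ones. It then agrees with an independent copy of itself with high probability, which means that
\begin{equation}\label{eq:01}
\pi(y)(1-\pi(y))\to0 .
\end{equation}

Finally we move $y$ sideways. Let $q=\lfloor w/m_-(s)\rfloor$. With high probability $A^q$ stays above level $-4w$. Then, for a given $h(y)$, the variable $\chi$ is a function of $S_q-y$, of the later negative pieces and of $B$.

Condition on which of the first $q$ pieces are equal to one of the blocks $(0,-e_1)$ and $(0,e_2,e_2-e_1)$, and on the values of the other pieces. Up to a constant, $S_q$ is then $e_2$ times a binomial variable. Its success probability lies in $[\kappa/2,1/2]$, and with high probability its number of trials is at least $\kappa q/2$. By \eqref{eq:contra}, $\kappa^2q\to\infty$. So the total variation distance between $S_q$ and $S_q+e_2$ tends to zero, and
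\[
\pi(y+e_2)-\pi(y)\to0 .
\]
In view of \eqref{eq:01}, $\pi$ cannot cross the value $\frac12$ along the line $y+\Z e_2$. It vanishes far away on this line, because the paths have bounded diameter. Hence $\pi(y)\to0$.
\end{proof}

We now start the positive path at an endpoint of the negative one. For $N<i\leq2N$, let
\[
\Lambda_i=\max\{h(z)-h(S_i):\ z\text{ lies on both }A^i\text{ and }S_i+B\}.
\]
The site $S_i$ is common to the two paths, so $\Lambda_i\geq0$ is well defined.

\begin{proposition}\label{pr:far}
For every fixed $\rho\in(0,1)$, $\max_{N<i\leq2N}Q(\Lambda_i>\rho s)\to0$.
\end{proposition}

\begin{proof}
The law of $\Lambda_i$ is unchanged if we use the last $i$ pieces of $A^{3N}$ in place of $A^i$. Let $M=\lfloor\rho N/2\rfloor$. With high probability, $A^{3N}$ has height between $2.9s$ and $4s$, its last $2N$ pieces have total height at most $2.5s$, and its last $M$ pieces have total height less than $\rho s$. Hence
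\[
Q(\Lambda_i>\rho s)\leq o(1)+Q\big((A^{3N-M},B,S_{3N})\in\mathcal E\big).
\]
Here $\mathcal E$ is the set of triples $(\alpha,\beta,y)$ such that $-4s\leq h(y)\leq-2s$, the height of $\alpha$ is at most $4s$, and $\alpha$ meets $y+\beta$ at a level in $[h(y)+\rho s,-0.4s]$.

Let $\mathsf P$ be the law of this triple, and $\mathsf P'$ its law when $S_{3N}$ is replaced by an independent copy. Proposition \ref{pr:fixed}, with $\xi$ small enough, gives $\mathsf P'(\mathcal E)\to0$. The relative entropy of $\mathsf P$ with respect to $\mathsf P'$ is $\eta(3N)-\eta(M)$, which is bounded by Lemma \ref{le:scale}. The entropy inequality yields
\[
\mathsf P(\mathcal E)\leq\frac{\log2+\eta(3N)-\eta(M)}{\log(1/\mathsf P'(\mathcal E))}\longrightarrow0 .\qedhere
\]
\end{proof}

It remains to show that $\Lambda_i$ is not small either. Let $\Omega_0$ be the event that $A^N$ has height at least $3s/4$, that $A^{2N}$ has height at most $3s$, and that $B$ has height at least $9s$ and blocks of height less than $s/4$. By \eqref{eq:lln}, $Q(\Omega_0)\to1$. For $s^{-1/5}\leq\rho\leq\frac14$ put
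\[
F_i(\rho)=\begin{cases}\{\rho^2s<\Lambda_i\leq\rho s\}&\text{if }\rho>s^{-1/10},\\ \{\Lambda_i\leq\rho s\}&\text{if }\rho\leq s^{-1/10}.\end{cases}
\]

\begin{proposition}\label{pr:near}
Uniformly in $\rho\in[s^{-1/5},\frac14]$,
\[
\sum_{N<i\leq2N}Q(F_i(\rho)\cap\Omega_0)\leq C\rho^{1/7}N .
\]
\end{proposition}

\begin{proof}
The reason is that each of these events gives the true walk a way to turn back near level $h(S_i)$, whereas a trajectory has only one lowest level. We may assume $\delta\leq10^{-3}$.

If $\rho>s^{-1/10}$, put $M=\lceil\rho^3N\rceil$, $k'=\lceil\rho^4s\rceil$ and $k=\lceil\rho^5s\rceil$. Let $\Omega_i$ be the event that the last $M$ pieces of $A^i$ have total height in $[k',\rho^2s)$ and that $B$ has a renewal height in $[k,k']$. Apply \eqref{eq:markov} to these $M$ pieces and to the first $\lceil\rho^{9/2}s/m_+(s)\rceil$ positive pieces. With Lemma \ref{le:scale} this gives
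\begin{equation}\label{eq:omega}
Q(\Omega_i^c)\leq C\rho^{1/2-5\delta}.
\end{equation}
If $\rho\leq s^{-1/10}$, put $M=k=k'=0$ and let $\Omega_i$ be the sure event. In both cases Lemma \ref{le:scale} and \eqref{eq:wald} give
\begin{equation}\label{eq:costs}
\eta(2N)-\eta(M)\leq C\log(1/\rho),\qquad m_+(s)u_+(k)\leq C\rho^{-10\delta}.
\end{equation}

For $-3s\leq h(y)\leq-3s/4$, let $\mathcal B_y$ and $G_y$ be the sets of Lemma \ref{le:splice} with $\ell=1$ and $\theta=\rho^{1/2}$. Let $\mathcal C_y$ be the set of paths from $0$ which begin with an admissible negative bridge of height $s/2$, have all their levels in $[h(y)+k',0]$, and end at a level at most $h(y)+\rho s$.

Suppose that $F_i(\rho)\cap\Omega_0\cap\Omega_i$ occurs, and put $y=S_i$. Let $\beta$ be $y+B$ stopped at level $1$, and let $\alpha$ be $A$ stopped at its first visit to $\beta$. We claim that
\begin{equation}\label{eq:pair}
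\beta\in\mathcal B_y,\qquad\alpha\dashv\beta,\qquad\alpha\preceq A^{i-M},\qquad\alpha\in\mathcal C_y .
\end{equation}
The first assertion follows from $\Omega_i$, and the second from the definition of $\alpha$. The common sites of $A^i$ and $y+B$ have level at most $h(y)+\rho s\leq-s/2$. By $\Omega_0$ they all lie on $\beta$. If $M>0$, the highest one is above level $h(y)+\rho^2s$, so it belongs to $A^{i-M}$. If $M=0$, the site $y$ is itself common. This gives the third assertion. The fourth follows, since $A^{i-M}$ does not go below level $h(y)+k'$.

To sum over the possible endpoints $y$, define, for paths with $Q(\alpha\preceq A)>0$,
\[
\nu_y(\alpha)=\sum_{N<i\leq2N}Q\big(S_i=y,\ \alpha\preceq A^{i-M}\ \big|\ \alpha\preceq A\big),
\]
and put $\nu_y(\alpha)=0$ for other paths. Cover $[-3s,0]$ by at most $C/\rho$ disjoint adjacent intervals $I$, each made of $w=\lceil\rho s\rceil$ levels. Put
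\[
V_I(\alpha)=\sum_{y:\,h(y)\in I}\ \max_{\alpha'\preceq\alpha}\nu_y(\alpha').
\]
We claim that
\begin{equation}\label{eq:doob}
\sum_IE_Q[V_I(A)]\leq CN\log(1/\rho).
\end{equation}
Fix $i$, and let $Z_y$ be the conditional probability of $\{S_i=y\}$ given the first $i-M$ negative pieces. These pieces determine the event $\{\alpha\preceq A,\ \alpha\preceq A^{i-M}\}$. So the $i$-th term of $\nu_y(\alpha)$ is at most $E_Q[Z_y\mid\alpha\preceq A]$. Evaluated along $A$, this is the martingale $E_Q[Z_y\mid\mathcal F_t]$, where $\mathcal F_t$ is generated by $A$ stopped at time $t$.

Write $z_y=E_Q[Z_y]$. Doob's $L\log L$ inequality and the bound $x\log^+x\leq x\log x+1$ give
\[
E_Q\Big[\sup_tE_Q[Z_y\mid\mathcal F_t]\Big]\leq\frac{e}{e-1}\Big(2z_y+E_Q\big[Z_y\log(Z_y/z_y)\big]\Big).
\]
The sum over $y$ of the right side is $\frac e{e-1}(2+\eta(i)-\eta(M))$. Summing over $i$ and using \eqref{eq:costs}, we get \eqref{eq:doob}.

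Let $K=\rho^{2/3}N$, and call $I$ \emph{crowded} if $V_I(A)>K$. By \eqref{eq:doob}, the mean number of crowded intervals is at most $C\rho^{-2/3}\log(1/\rho)$. Let $N_I$ be the number of indices $i$ with $h(S_i)\in I$. The renewal property and \eqref{eq:wald} give $E_Q[N_I^2]\leq2U_-(w)^2\leq C\rho^{2-2\delta}N^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:crowded}
\sum_IE_Q\big[N_I\mathbf 1_{\{I\text{ crowded}\}}\big]\leq CN\rho^{1/6-\delta}\sqrt{\log(1/\rho)} .
\end{equation}

We are left with the intervals which are not crowded. For $h(y)\in I\cap[-3s,-3s/4]$ put
\[
g_y(\alpha)=\nu_y(\alpha)\,\mathbf 1_{\{V_I(\alpha)\leq K\}}\,\mathbf 1_{\{\alpha\in\mathcal C_y\}} .
\]
From now on, sums over $y$ are restricted to levels in $[-3s,-3s/4]$. Let $\Sigma$ be the sum over $i$ of the probability that $F_i(\rho)\cap\Omega_0\cap\Omega_i$ occurs and that the interval containing $h(S_i)$ is not crowded. By \eqref{eq:pair}, the independence of the two sequences of pieces and Lemma \ref{le:splice},
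\begin{align}
\Sigma&\leq\sum_y\sum_{\beta\in\mathcal B_y}\sum_{\alpha\dashv\beta}g_y(\alpha)\,Q(\alpha\preceq A)\,Q(\beta\preceq y+B)\notag\\
&\leq C\rho^{-10\delta}m_-(s)\sum_y\big(\theta E_0[g_y^*]+E_0[g_y^{G_y}]\big).\label{eq:sigma}
\end{align}

Since $V_I$ is non-decreasing along a path, every trajectory satisfies $\sum_{h(y)\in I}g_y^*\leq K$. This sum vanishes unless $X$ begins with an admissible negative bridge of height $s/2$. Hence
\[
\sum_yE_0[g_y^*]\leq C\rho^{-1}Ku_-(s/2).
\]

For the other term, let $\tau_I$ be the first time $t$ such that $(X_0,\dots,X_t)\in\mathcal C_y$ and $X_t\in G_y$ for some $y$ with $h(y)\in I$. For fixed $\omega$ this is a stopping time, and
\[
\sum_{h(y)\in I}g_y^{G_y}\leq K\mathbf 1_{\{\tau_I<\infty\}} .
\]
Let $D_I$ be the event that $X$ begins with an admissible negative bridge of height $s/2$, that it reaches level $1$, and that its lowest level before the first visit to level $1$ lies in $I\cup(I+w)$. The quenched Markov property at $\tau_I$ and the definitions of $\mathcal C_y$ and $G_y$ give $P_0(D_I)\geq\theta P_0(\tau_I<\infty)$. A trajectory belongs to at most two of the events $D_I$. Hence
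\[
\sum_yE_0[g_y^{G_y}]\leq2\theta^{-1}Ku_-(s/2).
\]

Since $m_-(s)u_-(s/2)\leq C$, we deduce from \eqref{eq:sigma} that
\[
\Sigma\leq C\rho^{-10\delta}K(\theta\rho^{-1}+\theta^{-1})\leq C\rho^{1/6-10\delta}N .
\]
Together with \eqref{eq:omega} and \eqref{eq:crowded}, this proves the proposition.
\end{proof}

We can now conclude. Fix $\rho_0\leq\frac14$, put $\rho_{j+1}=\rho_j^2$, and stop at the first $j$ for which $\rho_j\leq s^{-1/10}$. The events $F_i(\rho_j)$ cover $\{\Lambda_i\leq\rho_0s\}$. Averaging over $N<i\leq2N$ and using Propositions \ref{pr:far} and \ref{pr:near}, we obtain
\[
1\leq o(1)+C\sum_{j\geq0}\rho_0^{2^j/7} .
\]
The constant $C$ does not depend on $\rho_0$, so this is false for $\rho_0$ small enough. Hence no sequence satisfies \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lln}]
The assumptions are preserved by permutations of the coordinates, so it is enough to bound $h(X_t)$. By symmetry and Theorem \ref{th:main}, there is $c_1=c_1(d)>0$ such that
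\begin{equation}\label{eq:decay}
p^\pm(r,r^2)\leq\kappa^{-1/2}r^{-c_1}\qquad(r\geq1).
\end{equation}
Fix an integer $D\geq2$ with $Dc_1\geq d+1$, and an integer $l_0$ which is large in terms of $d$ and $\kappa$. Put $l_{k+1}=l_k^{12D}$ and $\lambda_k=\frac12(\frac54)^k$. We prove by induction that
\begin{equation}\label{eq:ind}
P_0\big(|h(X_t)|=l_k\text{ for some }t\leq\lambda_kl_k\big)\leq\exp(-l_k^{1/4}).
\end{equation}
For $k=0$ the event is empty. Assume \eqref{eq:ind} for some $k$, and write
\[
l=l_k,\qquad\lambda=\lambda_k\leq l,\qquad K=l^3,\qquad r=K^D,\qquad L=r^4=l_{k+1}.
\]
Let $T_j$ be the hitting time of level $j$. By symmetry it suffices to show that $P_0(T_L\leq\frac54\lambda L)\leq\frac12\exp(-L^{1/4})$.

We first discard the levels where the walk moves quickly. Call a time $t$ \emph{fast} if $|h(X_{t'})-h(X_t)|=l$ for some $t'\in[t,t+\lambda l]$. Call a level \emph{spoiled} if the walk is there at a fast time $t\leq2\lambda L$. Let $\varepsilon=\exp(-l^{1/4}/2)$. Call a level \emph{bad} if it contains a site $x$ with $\|x\|_\infty\leq2\lambda L$ and $P_{x,\omega}(0\text{ is fast})>\varepsilon$.

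By \eqref{eq:ind} and Markov's inequality, a given level is bad with probability at most $(4\lambda L+1)^{d-1}\varepsilon$. These events are independent along each residue class modulo $l^2$. As $L$ is a fixed power of $l$, we have $(4\lambda L+1)^d\varepsilon\leq e^{-1}$. A union bound over the classes and their subsets shows that there are at most $\sqrt L$ bad levels, except with probability $l^2\exp(-\sqrt L/l^2)$.

The same bound holds for the number of fast times $t\leq2\lambda L$ at which the walk is at a level that is not bad. Indeed, given $\omega$ and the past, a time $t$ has this property with probability at most $\varepsilon$, and the property is decided by time $t+l^2$. Therefore
\begin{equation}\label{eq:spoiled}
P_0\big(\text{more than $2\sqrt L$ levels are spoiled}\big)\leq2l^2\exp(-L^{1/3}).
\end{equation}

Next we use \eqref{eq:decay} to force the walk to come back. Call a level $j\in[0,L-r]$ with $T_{j+r}<\infty$ \emph{returning} if the walk is at level $j$ at some time in $(T_j+K,T_{j+r})$. Call it \emph{direct} if it is not returning and $T_{j+r}-T_j\leq r^2$.

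If $j$ is direct, then at some time in $[T_j,T_j+K]$ the walk starts from a site of level $j$, within distance $K$ of $X_{T_j}$, and makes a crossing of the kind counted by $p^+(r,r^2)$. Given the path up to $T_j$, the environment at levels $j$ and above has its original law. So the conditional probability that $j$ is direct is at most
\[
(K+1)(2K+1)^{d-1}p^+(r,r^2)\leq\tfrac1{100}.
\]
Whether $j$ is direct is known at time $T_{j+r}$. We compare with a binomial variable in each residue class modulo $r$ and get, for an absolute constant $c_2>0$,
\begin{equation}\label{eq:direct}
P_0\big(\text{more than $L/50$ levels are direct}\big)\leq r\exp(-c_2L/r).
\end{equation}

Suppose now that $T_L\leq\frac54\lambda L$ and that the events in \eqref{eq:spoiled} and \eqref{eq:direct} both fail. Since $\sum_j(T_{j+r}-T_j)\leq rT_L$, at most $2\lambda L/r$ levels $j\in[0,L-r]$ have $T_{j+r}-T_j>r^2$. At most $2\sqrt L(r+1)$ levels $j$ have a spoiled level in $[j,j+r]$. So at least $0.9L$ levels $j$ are returning and have no spoiled level in $[j,j+r]$. Call these levels \emph{good}.

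For a good level $j$, choose a visit time $t_j\in(T_j+K,T_{j+r})$ to level $j$, and let $j+\sigma_j$ be the highest level reached by time $t_j$. Then $0\leq\sigma_j<r$. During $[T_j,t_j]$ the walk goes from level $j$ to level $j+\sigma_j$ and back. Each of the two trips contains $\lfloor\sigma_j/l\rfloor$ successive displacements by $l$ levels, none of which starts at a fast time. As $K\geq6\lambda l$, it follows that
\[
t_j-T_j\geq\max\big(K,\ 2\lambda(\sigma_j+1-l)\big)\geq\tfrac32\lambda(\sigma_j+1).
\]
Select the lowest good level $j$, then the lowest good level above $j+\sigma_j$, and so on. The selected intervals $[j,j+\sigma_j]$ cover all good levels. The corresponding time intervals $[T_j,t_j]$ are disjoint and contained in $[0,T_L]$. Thus
\[
T_L\geq\tfrac32\lambda\cdot0.9L>\tfrac54\lambda L,
\]
a contradiction. So $P_0(T_L\leq\frac54\lambda L)$ is at most the sum of the bounds in \eqref{eq:spoiled} and \eqref{eq:direct}, which is less than $\frac12\exp(-L^{1/4})$. This proves \eqref{eq:ind} for all $k$.

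Finally, for $n\geq l_0^2$ choose $k$ with $l_k\leq\sqrt n<l_{k+1}$. Then $l_k\geq n^{1/(24D)}$ and $\lambda_k\geq c(d,\kappa)(\log n)^{b_0}$, where $b_0=\log(5/4)/\log(12D)$. By \eqref{eq:ind} and a union bound over times and positions, the probability that some time $t\leq n$ is fast at scale $l_k$ is at most $(n+1)(2n+1)^d\exp(-l_k^{1/4})$. If no such time exists, then
\[
\max_{t\leq n}|h(X_t)|\leq l_k+n/\lambda_k\leq\sqrt n+n/\lambda_k .
\]
The theorem follows with $b=\min(b_0,1/(100D))$.
\end{proof}

\end{document}
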